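\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\step}[2]{\medbreak\noindent{\bf Step #1} ({\em #2\/}).}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}

\title{Selection networks of asymptotically optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the $t$ largest of $n\ge2t$ elements can be selected by a
network of $(1+o(1))(n-t)\log_2t$ comparators as $t\to\infty$.  This
matches Alekseev's lower bound of 1969.  In particular, the smallest
median network has $(\frac12+o(1))n\log_2n$ comparators; the best
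earlier constant was $1.8927\ldots$ in place of $\frac12$.  The
construction adapts the sampled pivots of Floyd and Rivest's algorithm
{\sc Select} to comparisons that are fixed in advance.
\end{abstract}

\begin{quotation}
\noindent{\bf Key words.} Selection, medians, comparator networks,
sampling, computational complexity.
\end{quotation}

\section{Introduction}
\label{s:intro}
A {\em comparator\/} joins two wires and leaves the smaller of their
values on one of them and the larger on the other.  A {\em network\/}
on $n$ wires is a sequence of comparators that does not depend on the
input, and its {\em size\/} is the number of comparators.  It is an
{\em $(n,t)$-selector\/} if it always delivers the $t$ largest input
values, in any order, to $t$ designated wires.  (Equal values are
allowed.)  Let $U(n,t)$ be the least size of an $(n,t)$-selector, and
$V(n,t)$ the least size of a network that delivers the $t$th largest
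value to one designated wire.  Since $U(n,t)=U(n,n-t)$, we may assume
$t\le n/2$.

The problem of determining these numbers is classical; see
\cite[\S5.3.4]{knu}.  Alekseev \cite{ale} proved in 1969 that
\begin{equation}
U(n,t)\ge(n-t)\lceil\lg(t+1)\rceil,
\label{alekseev}
\end{equation}
and Yao \cite{yao} showed that this is asymptotically exact for fixed
$t$.  Yao's tournament method is efficient only when $t$ is small
relative to $n$.  For the median, \eqref{alekseev} gives about
$\frac12n\lg n$.  The sorting network of \cite{aks} has size
$O(n\lg n)$, with a very large constant.  Pippenger \cite{pip} used
expanders to build $(n,n/2)$-selectors of size $(2+o(1))n\lg n$, and
Jimbo and Maruoka \cite{jima} replaced $2$ by any constant above
$3/\lg3=1.8927\ldots$.  We know of no later improvement on either side,
so the constant for the median has been known only up to a factor of
about $3.8$.  Networks that may fail on a small fraction of the input
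permutations can be much smaller \cite{lms}; ours never fail.

Our goal is to close the gap.  We show that \eqref{alekseev} is
asymptotically exact for {\em all\/} ranks:
\begin{equation}
U(n,t)\sim V(n,t)\sim(n-t)\lg t\quad
\mbox{as $t\to\infty$, uniformly in $n\ge2t$.}
\label{main}
\end{equation}

We start from the algorithm {\sc Select} of Floyd and Rivest
\cite{flri}, as analyzed by Kiwiel \cite{kiw}.  There a sample supplies
a low and a high pivot, whose ranks lie on either side of the target by
a gap that exceeds the sampling deviation.  Most elements are discarded
by comparisons with the pivots, and costly methods are applied only to
small sets.  We follow the same plan.  Sampling with a gap splits the
wires into a low set, a high set and a small buffer, with few values
misplaced.  The low and high wires are then compared only with pivots
drawn from the buffer.  A network cannot tell which pivots have been
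displaced by these comparisons, so it must keep repairing them, and the
repairs account for almost all of its size.

Treating the low and high wires separately in this way gives median
networks of size $(1+o(1))n\lg n$.  To save the remaining factor of two,
we let one stream of pivots meet both kinds of wires.  At any moment
the stream helps only one side, depending on whether its pivots are low
or high.  By default each side is helped half of the time, which
suffices if the misplaced values are spread evenly.  A part of the
network where they are concentrated must borrow time from the other
side.  We show that a comparator network can detect such parts and
switch its own pivots accordingly.

Several ingredients come from earlier work.  Counting misplaced values
and reducing their number with expanders goes back to \cite{aks,pip}.
Our repair step is a tournament of the kind used in \cite{yao}, and our
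pivots are maintained by the schedule of the oblivious simulation in
\cite{pifi}.  Switching requires negation, which we obtain from the
known total number of large values, as Berkowitz \cite{ber} and Valiant
\cite{val} did for monotone circuits computing slice functions.

The network {\sc Median} is described in \S\ref{s:net}, and its
components are examined in \S\ref{s:prelim}.  The switching of pivots
is the subject of \S\ref{s:switch}.  Correctness and size are
established in \S\ref{s:median}, and \eqref{main} is derived in
\S\ref{s:ranks}.

We write $\lg$ for $\log_2$ and $x_+$ for $\max\{x,0\}$.  Functions and
inequalities applied to vectors act componentwise.

\section{The network {\sc Median}}
\label{s:net}
Comparators commute with nondecreasing maps.  Hence a network is an
$(n,t)$-selector iff it moves all ones to the designated wires on every
zero-one input with exactly $t$ ones.  Until \S\ref{s:ranks} only such
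inputs are considered.

\subsection{Parameters and conventions}
Fix a power of two $h\ge2$, and let $N$ be an upper bound on the number
of wires.  Asymptotic notation refers to $N\to\infty$ with $h$ fixed,
and $N$ is assumed to be large.  With $\lambda:=\lg N$, set
\begin{equation}
\begin{gathered}
d:=2\lceil\lambda^{1/3}\rceil,\quad b:=2^d,\quad
g:=\lceil\lambda^{1/5}\rceil,\quad s:=2^{d/2-g},\\
C:=3\lceil\lambda\rceil,\quad\sigma:=s/(2C),\quad
\eps:=b^{-2},\quad\delta:=b^{-12}.
\end{gathered}
\label{param}
\end{equation}
Thus $b$ exceeds every fixed power of $\lambda$, every fixed power of
$b$ is $N^{o(1)}$, and
\begin{equation}
\lg\sigma=(1-o(1))\,d/2.
\label{sigma}
\end{equation}
We write $x\lesssim y$ if $x\le b^cy$ for a constant $c$ that depends
only on $h$.

To {\em sort\/} $m$ wires means to apply Batcher's network \cite{bat},
which has size $O(m\lg^2m)$; the largest value comes first.  To
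{\em deal\/} a pile (a set of wires) into $a$ parts means to sort it
and assign its wires to the parts cyclically.  Each part then receives
a fraction $1/a$ of the wires and of the ones, up to an additive error
less than $1$.

We shall split the wires into a set $X$ of {\em low\/} wires, a set $Y$
of {\em high\/} wires and a {\em buffer\/} $Z$.  A {\em stray\/} is a
one on a low wire or a zero on a high wire.  After the split, wires of
$X\cup Y$ are compared only with buffer wires; a low wire always
receives the minimum and a high wire the maximum.  Thus a stray never
appears on a wire that had none.

\subsection{Sweeps and rounds}
A {\em station\/} of rank $\rho$ is a set of buffer wires, divided into
a {\em register\/} of $b$ wires and a {\em pool}.  One wire of the
pool, the {\em pivot}, carries the $\rho$th largest value of the pool.
To {\em refresh\/} a register wire, we let it trade places with the
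pivot wire (this only renames wires) and then restore the pivot as in
Lem.~\ref{l:pivot}.  The register positions are labelled by
$\{0,1\}^d$.

\begin{algorithm}
\label{a:sweep}
{\sc Sweep} (Passes a station over a list of $L$ low wires, a list of
$L$ high wires, or both; $L\ge b^2$ is a multiple of $b$.)
\step1{Initiation}
Cut each list into consecutive {\em blocks\/} of $b$ wires.  Refresh
all register wires.  Perform Steps 2--4 for $i=1,\ldots,L/b$.
\step2{Comparison with pivots}
Compare the register, wire by wire, with the $i$th low block and then
with the $i$th high block (omitting a list that is absent).
\step3{Tournament}
For $l=1,\ldots,d$, compare all pairs of register wires whose labels
differ only in bit $l$, sending the minimum to the label with bit $0$.
\step4{Repair}
Refresh every register wire whose label has at most $d/2-g$ zeros or at
most $d/2-g$ ones.
\end{algorithm}

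A {\em round\/} on a set $W$ of low (or high) wires lists $W$ in the
order given by Lem.~\ref{l:order}, cuts the list into one or more
{\em segments}, and submits each segment to a sweep.

\subsection{The main construction}
Let $K$ be a multiple of $2^{\lceil\sqrt\lambda\rceil}$ such that
\begin{equation}
n:=2(1+\eps)K^{2h+3}\in[N/4,N],
\label{nK}
\end{equation}
and put
\[
t:=n/2,\quad z:=\eps K^{2h+3},\quad\ell:=K^{h+3},\quad
I:=\{1,\ldots,K^h\},\quad J:=\lceil\log_\sigma K\rceil.
\]
For each constant $c$, $b^c$ divides $K$ and is $o(K)$.  In particular,
the pile sizes used below are integers.

We need two chains $\cA_0,\ldots,\cA_{h-1}$ and
$\cB_0,\ldots,\cB_{h-1}$ of partitions of $I$.  Both $\cA_j$ and
$\cB_j$ have $K^j$ classes of size $K^{h-j}$.  The finest partitions
$\cA_{h-1}$ and $\cB_{h-1}$ are given by Lem.~\ref{l:part}, and each
coarser one arises by merging classes of the next in groups of $K$.

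The sets $X$ and $Y$ will be cut into {\em rows\/} $X_i$ and $Y_i$,
$i\in I$, of $\ell$ wires each.  A {\em batch\/} of level $j$ is a set
$\bigcup_{i\in v}X_i$ with $v\in\cA_j$, or $\bigcup_{i\in v}Y_i$ with
$v\in\cB_j$.  Some buffer wires will serve as {\em records}, and the
others are {\em free}.  An {\em ordinary\/} round has one segment,
which is swept alone by the station made of all $P$ free wires.  Its
rank is $\lceil3P/4\rceil$ for low wires and $\lceil P/4\rceil$ for
high wires; these are the two pivots of {\sc Select}.  To {\em thin\/}
at level $j$ means to make one ordinary round on every batch of level
$j$.

\begin{algorithm}
\label{a:median}
{\sc Median} (Selects the $n/2$ largest of $n$ values.)
\step1{Sampling}
Apply Lem.~\ref{l:sample}.  Choose $X\subset X_0$ and $Y\subset Y_0$ of
size $K^{2h+3}$, and cut them into rows.  The other $2z$ wires form
$Z$.
\step2{Recording}
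Sort $Z$.  Give each row $X_i$ a record of $\ell/b^3$ wires from the low
end of $Z$, and each row $Y_i$ one from the high end.  Split each row
into groups of $b^3$ wires, and compare each wire of its record with
all wires of one group, using every group once.
\step3{Head start}
Make $3J$ ordinary rounds on every row.  Thin at level $0$.
\step4{Shared rounds}
For $j=1,\ldots,h-1$, perform the {\em $X$-turn\/} and then the
{\em $Y$-turn\/} of level $j$.  The $X$-turn has three parts.
\begin{itemize}
\item[(a)]
Spend half of each record to form piles $S_i$, $i\in I$, as in
Lem.~\ref{l:station}.  Make $S_i$ a station of rank $|S_i|/2$.
\item[(b)]
Repeat $J$ times: make a round on every low batch of level $j$ and on
every high row, as follows.  Cut the list of the batch of $v\in\cA_j$
into segments of length $\ell$, indexed by $i\in v$.  Let $S_i$ sweep
segment $i$ together with the list of $Y_i$.
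\item[(c)]
Free all buffer wires outside the remaining records.  Thin at level
$j$.
\end{itemize}
The $Y$-turn is obtained by interchanging $X$ with $Y$, $\cA$ with
$\cB$, and zeros with ones.
\step5{Cleanup}
Make $3J$ ordinary rounds on every batch of level $h-1$.
\step6{Termination}
Sort $Z$.  Designate $Y$ and the first $z$ wires of $Z$.
\end{algorithm}

\begin{remarks}
\label{r:median}
(a)
All sets, orders and ranks above are fixed before the input is seen, so
{\sc Median} is a network.  Only the values in the stations depend on
the input.

(b)
Since the input has $n/2$ ones, at all times after Step 1
\begin{equation}
\mbox{ones in }Z=z-(\mbox{strays in }X)+(\mbox{strays in }Y).
\label{balance}
\end{equation}
Thus it suffices to show that Step 5 leaves no strays.

(c)
Informally, $J$ effective rounds divide the number of strays by $K$.
In an $X$-turn most stations have pivots equal to one and clean their
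high rows.  The stations of a low batch whose records show many strays
switch to zero and clean that batch instead.  Such a batch is cleaned
in both turns, and the others in one.
\end{remarks}

\section{Preliminary analysis}
\label{s:prelim}

\subsection{Sampling deviations and the initial split}
As in \cite{kiw}, sampling is controlled by the following tail bound
\cite{hoe,chv}.

\begin{fact}
\label{f:tail}
Suppose a fraction $p$ of a finite set is marked, and $m$ elements are
drawn uniformly at random, with or without replacement.  For $a\ge0$,
at least $pm+a$ of them are marked with probability at most
$e^{-2a^2/m}$.
\end{fact}

The samples of a network are fixed before its input.  We therefore
first reduce the number of possible inputs by sorting small groups.

\begin{lemma}
\label{l:sample}
For $N/4\le n\le N$ and $0\le t\le n$, there is a network of size
$o(n\lambda)$ with disjoint sets of wires $X_0$ and $Y_0$ such that
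$|X_0|\ge n-t-2\delta n$ and $|Y_0|\ge t-2\delta n$.  On every input
with $t$ ones, it leaves at most $\delta n$ ones on $X_0$ and at most
$\delta n$ zeros on $Y_0$.
\end{lemma}
\begin{proof}
Let $m:=\delta^{-4}$.  Split the wires into
$G:=\lceil n/m\rceil\le2\delta^4n$ groups of size at most $m$, and sort
each group.  At most $(m+1)^G$ patterns can result.

Next, pick $\lfloor n/m\rfloor$ disjoint samples of size $m$ at random.
Call a sample {\em rich\/} if it has at least $tm/n+\delta m$ ones, and
{\em poor\/} if it has at most $tm/n-\delta m$.  Fix a pattern and
$y:=\lceil\delta n/m\rceil$ of the samples.  Their union is a random
sample of size $ym$, so by Fact~\ref{f:tail} they are all rich with
probability at most $e^{-2\delta^2ym}\le e^{-2\delta^3n}$; likewise for
poor.  The number of these events is at most
$2(m+1)^G2^G\le\exp(2\delta^4n\ln(4m+4))$, which is less than
$e^{2\delta^3n}$.  Hence we may fix the samples so that, for every
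pattern, fewer than $\delta n/m$ are rich and fewer than $\delta n/m$
are poor.

Sort each sample.  Put its positions $i\ge tm/n+\delta m$ into $X_0$
and its positions $i\le tm/n-\delta m$ into $Y_0$.  Only rich samples
contribute ones to $X_0$, and only poor ones contribute zeros to $Y_0$.
We have $|X_0|\ge n-t-\delta n-m$ and $|Y_0|\ge t-\delta n-n/m-m$, and
the size is $O(n\lg^2m)=O(nd^2)=o(n\lambda)$.
\end{proof}

Since $z\ge2\delta n$, Step 1 of {\sc Median} is well defined.  From
then on each side has at most $\delta n\le3\delta|X|$ strays, and by
\eqref{balance} the buffer holds $z\pm\delta n$ ones.

\subsection{Pivot maintenance and sweeps}

\begin{lemma}
\label{l:pivot}
A pivot can be maintained through $e\le N^2$ refreshes by one initial
sort of the pool and $O(e\lambda^3)$ further comparators.
\end{lemma}
\begin{proof}
Number the positions of the pool by consecutive integers, so that the
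$\rho$th position has number $0$.  Let $W_a$ be the set of positions
with absolute value at most $a$.  A refresh puts the new wire at
position $0$.  After the $j$th refresh we sort $W_{2a}$, where $a$ is
the largest power of two dividing $j$.  Each of the $O(\lambda)$ powers
$a$ occurs at most $e/a$ times and costs $O(a\lambda^2)$.

Call $W_a$ {\em settled\/} if sorting the whole pool would change none
of its values.  We show by induction that $W_a$ is settled at time $j$.
Since $j-a$ is a multiple of $2a$, $W_{2a}$ was settled at time $j-a$.
So the values outside $W_{2a}$ could be divided into {\em upper\/}
ones, at least as large as all values in $W_{2a}$, and {\em lower\/}
ones, at most as large.  Their numbers equal the numbers of positions
before and after $W_{2a}$.  Since then nothing outside $W_{2a}$ has
been touched, and at most $a$ values inside it have been replaced.  If
upper values exist, then $a$ positions of $W_{2a}$ precede $W_a$.
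After the sort, every value in $W_a$ is therefore bounded above by an
old value of $W_{2a}$, and hence by all upper values.  The same
argument applies to the lower values, so $W_a$ is settled.
\end{proof}

We say that a sweep {\em filters\/} one of its lists if, for some
$y\ge0$, there are $y$ blocks of that list that held at least $sy$
strays in total before the sweep, and after the sweep all strays of the
list lie in at most $y$ blocks.

\begin{lemma}
\label{l:sweep}
{\rm(a)} Apart from the initial sort of the pool, a sweep takes at most
$(d/2+3)L$ comparators, even if both lists are present.

{\rm(b)} If the station holds fewer than $\rho$ ones throughout the
sweep, the low list is filtered.  If it holds at least $\rho+b$ ones
throughout, the high list is filtered.
\end{lemma}
\begin{proof}
(a) Steps 2 and 3 take at most $2b+db/2$ comparators for each $i$.  By
Fact~\ref{f:tail}, Step 4 refreshes at most
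$2be^{-2g^2/d}=o(b/\lambda^3)$ wires.  By Lem.~\ref{l:pivot}, the
refreshes of Steps 1 and 4 cost $O(b\lambda^3)+o(L)=o(L)$ in all.

(b) In the first case every refreshed wire carries a zero.  Consider
Step 3.  The number of ones on labels with prefix $x_1\ldots x_l$ after
stage $l$ is at most the number on labels with prefix
$x_1\ldots x_{l-1}$ before that stage, and at most half of it if
$x_l=0$.  Thus if the register enters Step 3 with at most $s$ ones, no
label with more than $d/2-g$ zeros receives a one, and Step 4 clears
the register.  Since networks are monotone, Step 4 removes at least $s$
ones if the register enters with more than $s$.

Call $i$ {\em bad\/} if the register is not all zero after Step 4 for
$i$, and let $y$ be the number of bad indices.  A maximal run of bad
indices starts with a zero register, and at least $s$ ones are removed
for each index of the run.  Ones enter the register only from low
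blocks, because the register receives the minimum when compared with a
high block.  Hence the low blocks with bad indices held at least $sy$
ones.  A low block that meets a zero register is cleared, so only the
successors of bad blocks can retain strays.

In the second case every refreshed wire carries a one, and the argument
is symmetric.
\end{proof}

The records have at most $2z/b$ wires in total, so a fraction
$1/2+o(1)$ of the free wires carry ones during any ordinary round.
Hence {\em the segment of an ordinary round is always filtered}.

\subsection{Efficiency of rounds}
At any point of the construction, the {\em cells\/} are the single
wires, the rows, and the blocks and segments of all earlier rounds.
Each wire takes part in $O(\lambda)$ rounds, so there are at most $N^2$
cells.

\begin{lemma}
\label{l:order}
Any set $W$ of wires whose size is a multiple of $b$ can be listed so
that
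\begin{equation}
|U\cap V|\le C(x+y)
\label{expand}
\end{equation}
whenever $U\subset W$ is a union of $x\ge1$ cells with
$|U|\le|W|/(2b)$, and $V$ is a union of $y\ge1$ blocks of the list.
\end{lemma}
\begin{proof}
Take a uniformly random order.  Fix $U$ and the indices of $y$ blocks,
and let $a:=C(x+y)\ge3y$.  The probability that $|U\cap V|\ge a$ is at
most
\[
\binom{by}{a}(2b)^{-a}\le\left(\frac{3y}{2a}\right)^a\le2^{-a}
\le N^{-3(x+y)}.
\]
There are at most $N^{2x+y}$ choices for given $x$ and $y$, and
$\sum_{x,y\ge1}N^{-x-2y}<1$.
\end{proof}

We call $W$ {\em $x$-covered\/} if its strays lie in a set $U\subset W$
with $|U|\le|W|/(2b)$ that is a union of at most $x$ cells.  A whole
row or segment counts as one cell, however many strays it holds.

\begin{lemma}
\label{l:round}
{\rm(a)} If $W$ is $x$-covered, then after a round on $W$ the strays of
the filtered segments lie in at most $x/\sigma$ blocks.  In particular,
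an ordinary round leaves at most $bx$ strays in $W$.

{\rm(b)} Let $W$ have at most $a$ strays, and let
$a+2r\le\eps|W|/4$.  Consider $i\ge1$ rounds on $W$, in each of which
at most $r$ segments, of total size at most $|W|/(4b)$, are not
filtered.  Afterwards $W$ is $(a\sigma^{-i}+2r)$-covered.  If $r=0$, at
most $b\lfloor a\sigma^{-i}\rfloor$ strays remain.
\end{lemma}
\begin{proof}
(a) Let $y$ be the sum, over the filtered segments, of the numbers in
the definition of filtering.  If $y\ge1$, then some $y$ blocks held at
least $sy$ strays, so $sy\le C(x+y)$ by \eqref{expand}.  Hence
$y\le Cx/(s-C)\le x/\sigma$.

(b) Initially $W$ is $a$-covered by single wires.  Suppose it is
$x$-covered with $x\le a+2r$.  By (a), after the next round its strays
lie in at most $x/\sigma$ blocks and $r$ segments.  The blocks have
total size at most $b\eps|W|/4=|W|/(4b)$, so $W$ is
$(x/\sigma+r)$-covered.  As $\sigma\ge2$, the claim follows by
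induction.  For $r=0$ the cover consists of blocks.
\end{proof}

\section{Switching the pivots}
\label{s:switch}
We treat the $X$-turn; the $Y$-turn is symmetric.  By \eqref{balance},
the records of the low rows consist of zeros when they are assigned.
Let $p_i$ be the fraction of ones in the record of $X_i$ at the end of
Step 2.  A record wire becomes one iff its group had a stray.  So if
$X_i$ had $a_i$ strays before Step 2, then
\begin{equation}
a_i/\ell\le p_i\le b^3a_i/\ell,\quad\mbox{and hence}\quad
\frac1{|I|}\sum_{i\in I}p_i\le3b^{-9}.
\label{pmean}
\end{equation}
For $\gamma>0$, let $\phi_\gamma(x):=\min\{1,(x/\gamma-1)_+\}$.  This
function vanishes iff $x\le\gamma$ and equals $1$ iff $x\ge2\gamma$.
At level $j$, let $q\in[0,1]^I$ be obtained by averaging $p$ over each
class of $\cA_j$, and define the {\em demand\/}
\begin{equation}
f:=\phi_{\eps^2}(q).
\label{demand}
\end{equation}
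By \eqref{pmean}, the mean of $f$ is at most $3b^{-5}\le\eps^2/2$.  A
low batch of level $j$ is {\em flagged\/} if $f=1$ on its class.

\subsection{Resolving conflicts}
A flagged batch needs nearly all of its stations, yet no high batch may
lose more than a small fraction of its own.  The following two lemmas
show that both needs can be met, by a peeling argument of the usual
kind for expanders.

\begin{lemma}
\label{l:part}
There are two partitions of $I$ into classes of size $K$ with the
following property.  If $U$ is a union of $x$ classes of either
partition and $|U|\le\eps|I|/2$, then at most $x/\sqrt K$ classes of
the other partition have more than $\eps K$ elements in $U$.
\end{lemma}
\begin{proof}
Choose the partitions independently at random.  Fix $U$ and the indices
of $y\ge1$ classes of the other partition.  The union of these classes
is a random sample of size $yK$.  By Fact~\ref{f:tail}, it has more
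than $\eps yK$ elements in $U$ with probability at most
$\exp(-\eps^2yK/2)$.  For given $y$, there are at most $N^{3y\sqrt K}$
choices with $x<y\sqrt K$.  Since $\eps^2\sqrt K/\ln N\to\infty$, the
sum of all these probabilities is less than $1$.
\end{proof}

Let $A$ and $B$ be the operators that average a vector over the classes
of $\cA_{h-1}$ and $\cB_{h-1}$.  Put $E_l:=B$ for even $l$ and
$E_l:=A$ for odd $l$.  Starting from $f^0:=f$, define
\begin{equation}
\begin{gathered}
f^{l+1}:=\phi_\eps(E_lf^l)\quad\mbox{for }l\ge0,\\
u^l:=0\quad\mbox{for }l\ge2h-1,\qquad
u^l:=(f^l-u^{l+1})_+\quad\mbox{for }0\le l<2h-1.
\end{gathered}
\label{peel}
\end{equation}
The vector $u:=u^0$ will tell the stations which side to serve.

\begin{lemma}
\label{l:split}
{\rm(a)} In every high batch, of any level, at most a fraction $8\eps$
of the indices have $u_i>1/4$.

{\rm(b)} In every flagged low batch of level $j$, at most a fraction
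$8\eps$ of the indices have $u_i<3/4$.
\end{lemma}
\begin{proof}
By Markov's inequality, the support of $f^1$ has at most $\eps|I|/2$
elements, and so it consists of fewer than $K^{h-1}$ classes.  By
Lem.~\ref{l:part}, the number of classes in the support of $f^l$ drops
by a factor of at least $\sqrt K$ whenever $l$ increases by one.  Thus
$f^l=0$ for $l\ge2h-1$, and $u^l=(f^l-u^{l+1})_+$ for all $l$.

We show $E_lu^l\le2\eps$ by downward induction.  On a class over which
$E_l$ averages, $f^{l+1}$ is constant.  If this constant is less than
$1$, then $E_lu^l\le E_lf^l<2\eps$ on the class.  Otherwise
$u^{l+1}=1-u^{l+2}$ there, so $u^l\le u^{l+2}$, and the claim follows
from $E_l=E_{l+2}$.

In particular, $Bu\le2\eps$ and $Au^1\le2\eps$.  Every class of $\cB_j$
is a union of classes of $\cB_{h-1}$, and likewise for $\cA_j$.  On a
flagged batch $u=1-u^1$.  Both assertions now follow from Markov's
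inequality.
\end{proof}

\subsection{Computing with piles}
We must produce stations whose fraction of ones is about $1-u_i$.  This
is not a monotone function of the records.  However, by
\eqref{balance}, a surplus of ones in some records means a deficit in
the rest of the buffer, up to the number of strays.

\begin{lemma}
\label{l:station}
For the $X$-turn of level $j$, there is a network of size $o(n)$ on $Z$
that forms disjoint piles $S_i$, $i\in I$, outside the remaining
records, of a common even size $P$ with
$K^{h-j+3}\lesssim P\le K^{h-j+3}$.  If the total number of strays is
$\lesssim K^{2h-j+1}$, then the fraction of ones in $S_i$ is
$1-u_i+o(1)$, uniformly in $i$.
\end{lemma}
\begin{proof}
Say that $y\in[0,1]^I$ is {\em stored\/} if we have disjoint piles
indexed by $I$, of a common size $K^{h-j+3}/2^a$ with
$1\le2^a\lesssim1$, such that the fraction of ones in pile $i$ differs
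from $y_i$ by $\lesssim K^{-2}$.  We first store $q$ and $1-q$, and
then evaluate \eqref{demand}--\eqref{peel}.

{\em The working pile.}
Deal every record (of both sides) into two parts, and do the same with
the pile of free wires.  One part of each record remains the record.
The other parts, and one part of the free wires, form a pile $G$ of $z$
wires.  Since $2K^h+1$ piles were dealt, \eqref{balance} shows that the
number $T$ of ones in $G$ satisfies
\begin{equation}
|T-z/2|\lesssim K^{2h-j+1}.
\label{total}
\end{equation}
There are fewer than $2h$ turns, so the fraction of ones in either part
of the record of $X_i$ differs from $p_i$ by $\lesssim1/\ell$.  For
$v\in\cA_j$, let $G_v\subset G$ consist of the parts from the records
of $X_i$, $i\in v$, and let $G_*$ be the rest of $G$.  The piles $G_v$
have a common size $M\le z/b$, of the form $K^{2h-j+3}/2^a$ with
$2^a\lesssim1$.  The fraction of ones in $G_v$ is within
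$\lesssim1/\ell$ of the value $q_v$ of $q$ on $v$.

Deal each $G_v$ into $h$ parts $G_v^0,\ldots,G_v^{h-1}$.  Dealing
$G_v^0$ into $K^h$ parts and keeping one for each $i\in v$ stores $q$.

{\em Negation.}
For $1\le l\le j$ and $w\in\cA_l$, unite the piles $G_v^l$ with
$v\subset w$, and deal the union into $K^j$ parts indexed by $\cA_j$.
Deal $G_*$ into $hK^j$ parts, and assign one to each $v\in\cA_j$.  Call
$w\in\cA_l$ a {\em side class\/} of $v$ if $w$ is disjoint from $v$ but
lies in the same class of $\cA_{l-1}$ as $v$.  The $j(K-1)$ side
classes of $v$ partition $I\setminus v$.  Let $Q_v$ consist of the
parts with index $v$ from these side classes, together with the part of
$G_*$ assigned to $v$.

The piles $Q_v$ are disjoint.  Each receives a fraction $1/(hK^j)$ of
the wires and of the ones of $G\setminus G_v$, up to an additive error
$O(K)$.  (The errors from the first dealing into $h$ parts add up to at
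most $K^j$, and are then divided by $K^j$.)  Put $M':=M/(hK^j)$ and
$T':=z/(2hK^j)$.  Then $M'\le T'\le|Q_v|$, and by \eqref{total} the
number of ones in $Q_v$ differs from $T'-q_vM'$ by
\[
\lesssim K^{2(h-j)+1}\lesssim M'/K^2.
\]
Sort $Q_v$ and keep positions $T'-M'+1,\ldots,T'$.  Their fraction of
ones differs from $1-q_v$ by $\lesssim K^{-2}$.  Dealing them among the
$K^{h-j}$ indices in $v$ stores $1-q$.

{\em Evaluation.}
Let $y$ and $y'$ be stored on disjoint wires.  Dealing into two parts
gives two stored copies of $y$, and repeated halving makes pile sizes
equal, say to $P'$.  Each of the following vectors can then be stored.
\begin{itemize}
\item
$Ay$ or $By$: unite the $K$ piles of each class and deal the union into
$K$ parts.
\item
$\phi_\gamma(y)$ for $\gamma\in\{\eps,\eps^2\}$: sort each pile and
keep positions $\gamma P'+1,\ldots,2\gamma P'$.
\item
$(y+y'-1)_+$: unite corresponding piles, sort, and keep the second
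half.
\end{itemize}
Each operation multiplies the errors by $\lesssim1$ and adds at most
$1/P'\lesssim K^{-4}$.  With zeros and ones interchanged, the same
operations turn $1-y$ and $1-y'$ into one minus the result.  Since
$(y-y')_+=(y+(1-y')-1)_+$, we can keep every vector of
\eqref{demand}--\eqref{peel} stored together with its complement,
starting from $q$ and $1-q$.  (The vector $u^{2h-1}=0$ is not needed,
as $u^{2h-2}=f^{2h-2}$.)  After $O(h)$ operations $1-u$ is stored, and
its piles are the $S_i$.

Each buffer wire takes part in $O(h)$ sorts, so the size is
$O(z\lambda^2)=o(n)$.
\end{proof}

\section{Analysis of the median network}
\label{s:median}
A row $X_i$ is {\em overfull\/} if $p_i>\eps/4$.  It is {\em robbed\/}
at level $j$ if the vector $u$ of the $Y$-turn of that level has
$u_i>1/4$.  It is {\em regular\/} at level $j$ if it is neither
overfull nor robbed at any level up to $j$.  The definitions for high
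rows are symmetric.  We regard Step 3 as level $0$.

\begin{lemma}
\label{l:invariant}
At the end of level $j$, where $0\le j\le h-1$:

{\rm(a)} every row that is regular at level $j$ has $\lesssim K^{h-j}$
strays;

{\rm(b)} every batch of level $j$ has $\lesssim K^{2(h-j)}$ strays.
\end{lemma}
\begin{proof}
We use induction on $j$ and argue for the low side.  The order of the
two turns will not matter, and the term $b$ in Lem.~\ref{l:sweep}(b) is
$o(P)$, so the same argument applies to the high side.

For $j=0$, a row that is not overfull has at most $\eps\ell/4$ strays
by \eqref{pmean}.  By Lem.~\ref{l:round}(b), the $3J$ rounds of Step 3
leave at most $b\ell/K^3=bK^h$ of them, which gives (a).  By
\eqref{pmean}, at most a fraction $12b^{-7}$ of the rows are overfull.
Hence $X$ is covered by these rows and $\lesssim K^{2h}$ single wires,
of total size at most $|X|/(2b)$.  Thinning gives (b) by
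Lem.~\ref{l:round}(a).

Let $j\ge1$ and $r:=K^{h-j}$.  By (b) for $j-1$, the total number of
strays is $\lesssim K^{j-1}r^2K^2=K^{2h-j+1}$.  Thus
Lem.~\ref{l:station} applies to both turns, and in each the station
size satisfies
\[
rK^3\lesssim P\le rK^3\le\ell/K.
\]
Let $W$ be a low batch of level $j$.  It has $r$ rows, and
$|W|=r\ell\ge r^2K^4$.  Let $x$ be its number of strays at the start of
the turn under consideration.  As $W$ lies in a batch of level $j-1$,
we have $x\lesssim r^2K^2$, and therefore
\begin{equation}
8x/P\le\eps r.
\label{capacity}
\end{equation}
Note that a station gains ones only by removing strays from low wires.

First, consider the {\em $Y$-turn}.  Here $S_i$ starts with
$(u_i+o(1))P$ ones and sweeps the row $X_i$.  Suppose $X_i$ is not
robbed at level $j$ and has at most $P/8$ strays.  Then $S_i$ always
holds fewer than $P/2$ ones, so all $J$ rounds on $X_i$ are filtered
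(Lem.~\ref{l:sweep}(b)).  Since $P/8\le\eps\ell/4$,
Lem.~\ref{l:round}(b) shows that they multiply the number of strays in
$X_i$ by at most $b/K$.  This applies to every regular row, which has
$\lesssim rK$ strays by (a) for $j-1$, and so (a) holds for $j$.

By Lem.~\ref{l:split}(a) and \eqref{capacity}, at most $9\eps r$ rows
of $W$ fail the two conditions above.  These rows and at most $bx/K$
single wires cover the strays of $W$, with total size at most
$|W|/(2b)$.  By Lem.~\ref{l:round}(a), after the thinning that ends the
turn,
\begin{equation}
\mbox{$W$ has }\lesssim x/K+r\mbox{ strays.}
\label{gain}
\end{equation}

If $W$ is {\em not flagged}, a better cover is available for the same
thinning.  The mean of $p$ over $W$ is less than $2\eps^2$, so at most
$8\eps r$ of its rows are overfull.  By Lem.~\ref{l:split}(a), at most
$8h\eps r$ have been robbed.  By (a), the other rows hold
$\lesssim r^2$ strays in total.  Thus $W$ is covered by $\lesssim r^2$
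cells of total size at most $|W|/(2b)$, and thinning gives (b).

Finally, let $W$ be {\em flagged}, and consider the {\em $X$-turn}.
Now $S_i$ starts with $(1-u_i+o(1))P$ ones.  By Lem.~\ref{l:split}(b),
at most $8\eps r$ of the $r$ stations of $W$ have $u_i<3/4$.  Together
these $r$ stations remove at most $x$ strays from $W$ during the turn,
so by \eqref{capacity} at most $\eps r$ of them remove more than $P/8$.
Every other station always holds fewer than $P/2$ ones, and filters its
segment in all $J$ rounds.  The unfiltered segments of a round have
total size at most $9\eps|W|\le|W|/(4b)$, and $x+2r\le\eps|W|/4$.  By
Lem.~\ref{l:round}(b), $W$ becomes $(x/K+2r)$-covered, so after
thinning \eqref{gain} holds for this turn too.  The two turns therefore
take the bound for $W$ from $r^2K^2$ to $r^2K$ and then to $r^2$, up to
factors $\lesssim1$.  This proves (b).
\end{proof}

\begin{theorem}
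\label{t:median}
For fixed $h$ and large $N$, {\sc Median} is an $(n,n/2)$-selector of
size at most $(1/2+2/h+o(1))\,n\lg n$.
\end{theorem}
\begin{proof}
By Lem.~\ref{l:invariant}(b), each batch of level $h-1$ enters Step 5
with $\lesssim K^2$ strays.  Since $\sigma^{3J}\ge K^3$,
Lem.~\ref{l:round}(b) shows that none remain.  By
Rem.~\ref{r:median}(b), the network is a selector.

Step 1 takes $o(n\lambda)$ comparators.  Steps 2 and 6, the networks of
Lem.~\ref{l:station} and the initial sorts of the pools take $O(n)$; the
station of free wires has to be set up only $O(h)$ times.  All other
comparators belong to sweeps.  By Lem.~\ref{l:sweep}(a), a pass over
all of $X$, all of $Y$, or both simultaneously costs at most
$(d/2+3)K^{2h+3}$.  Steps 3 and 5 make $12J$ passes, Step 4(b) makes
$2(h-1)J$ in all, and the thinnings make fewer than $4h$.  By
\eqref{sigma} and \eqref{nK},
\[
J(d/2+3)=(1+o(1))\lg K=(1+o(1))\frac{\lg n}{2h+3}.
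\]
As $K^{2h+3}\le n/2$, the size is at most
\[
(1+o(1))\,\frac{2h+10}{2h+3}\cdot\frac n2\lg n
\le\left(\frac12+\frac2h+o(1)\right)n\lg n.\qedhere
\]
\end{proof}

To remove the restriction \eqref{nK}, note that
\begin{equation}
U(n,t)\le U(n',t')\quad\mbox{if}\quad t\le t'\ \mbox{and}\
n-t\le n'-t'.
\label{pad}
\end{equation}
Indeed, feed $t'-t$ inputs of an $(n',t')$-selector with $+\infty$ and
the other surplus inputs with $-\infty$.  The routes of these values do
not depend on the data, so the comparators they meet can be replaced by
renamings of wires.

\begin{corollary}
\label{c:median}
$U(2t,t)\le(1+o(1))\,t\lg t$ as $t\to\infty$.
\end{corollary}
\begin{proof}
Fix $h$ and let $N:=4t$.  Take the least multiple $K$ of
$2^{\lceil\sqrt\lambda\rceil}$ for which $2(1+\eps)K^{2h+3}\ge2t$.
Since $2^{\lceil\sqrt\lambda\rceil}=o(K)$, \eqref{nK} holds with
$n=(2+o(1))t$.  By Thm~\ref{t:median} and \eqref{pad},
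$\limsup U(2t,t)/(t\lg t)\le1+4/h$, and $h$ is an arbitrary power of
two.
\end{proof}

\section{Arbitrary ranks}
\label{s:ranks}
We recall Alekseev's argument \cite{ale}, in the form
$U(n,t)\ge(n-t)\lg(t+1)$.  Label each wire, at each point of a
selector, by the least number of input ones that can put a one there.
A comparator turns labels $a\le a'$ into $a$ and a label at most
$a+a'\le2a'$, so it at most doubles the product of the labels.  This
product is initially $1$, and at the end each of the $n-t$ undesignated
wires has a label of at least $t+1$.

We also have \cite[\S5.3.4]{knu}
\begin{equation}
U(n,t)\le V(n,t)\le U(n,t)+t-1.
\label{UV}
\end{equation}
For the second inequality, find the minimum of the designated wires.
For the first, suppose the $t$th largest value always leaves on the
same wire.  Then exchanging two inputs of adjacent ranks never changes
the set of wires that receive the $t$ largest values.

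\begin{theorem}
\label{t:all}
As $t\to\infty$, uniformly in $n\ge2t$, both $U(n,t)$ and $V(n,t)$
equal $(1+o(1))(n-t)\lg t$.
\end{theorem}
\begin{proof}
Only the upper bound on $U$ remains.  We first show that, uniformly in
$t\le n/2$,
\begin{equation}
U(n,t)\le(1+o(1))(n-t)\lg n\quad\mbox{as }n\to\infty.
\label{lgn}
\end{equation}
Use \eqref{param} with $N:=2n$.  Let $t':=t+\lceil n/b\rceil$, let $x$
be the least multiple of $b$ with $x\ge n-2t+n/b$, and put
$n':=2t'+x=n+O(n/b)$.  By \eqref{pad}, it suffices to build an
$(n',t')$-selector.

Lemma~\ref{l:sample} gives a set $X_0$ of at least $x+t'-2\delta n'$
wires that carry at most $\delta n'$ ones.  Since $t'\ge n/b$, we can
choose disjoint sets $X,F\subset X_0$ with $|X|=x$ and
$|F|=\lceil\eps n\rceil$.  Regard $X$ as the set of low wires and $F$
as a station of rank $\lceil|F|/2\rceil$.  This station never holds
more than $\delta n'$ ones, so it filters every list it sweeps.  Also
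$\delta n'\le\eps x/4$.  By Lem.~\ref{l:round}(b),
$\lfloor\log_\sigma N\rfloor+1$ rounds on $X$ remove all of its ones.
By Lem.~\ref{l:sweep}(a) and \eqref{sigma}, the cost so far is
$x\lg n+o(n\lg n)$.  All $t'$ ones now lie on the other $2t'$ wires,
where Cor.~\ref{c:median} selects them with at most
$(1+o(1))t'\lg n$ comparators.  Since $x+t'=n-t+O(n/b)$, \eqref{lgn}
follows.

If $n\le t\lg^2t$, then $\lg n\sim\lg t$ and we are done.  Otherwise
let $n_0:=t\lceil\lg t\rceil$.  Starting with any $t$ wires, repeatedly
adjoin at most $n_0-t$ new wires and select the $t$ largest values.
This takes $\lceil(n-t)/(n_0-t)\rceil\sim(n-t)/(n_0-t)$ selectors.  By
\eqref{pad} and \eqref{lgn}, each has size at most
$(1+o(1))(n_0-t)\lg t$.
\end{proof}

\begin{corollary}
\label{c:all}
The smallest network that finds a median of $n$ values has size
$(\frac12+o(1))n\lg n$.  Moreover, as $n\to\infty$,
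\[
U(n,t)\sim V(n,t)\sim(n-t)\lceil\lg(t+1)\rceil
\quad\mbox{uniformly in }1\le t\le n/2.
\]
\end{corollary}
\begin{proof}
The first claim follows from Thm~\ref{t:all}, \eqref{UV} and
$U(n,t)=U(n,n-t)$.  For the second, use Thm~\ref{t:all} for large $t$.
For each of the finitely many other values of $t$, use \eqref{UV} and
Yao's theorem \cite{yao} that $U(n,t)=n\lceil\lg(t+1)\rceil+o(n)$ for
fixed $t$.
\end{proof}

\begin{remarks}
\label{r:all}
(a)
Corollary~\ref{c:all} improves the constants $2$ of \cite{pip} and
$1.8927\ldots$ of \cite{jima} to the optimal value $\frac12$.  Since
sorting needs $\lg n!\sim n\lg n$ comparators, a median network is
asymptotically at most half as large as any sorting network.

(b)
We have allowed comparators of either orientation and arbitrary
designated wires.  The standardization of \cite[Ex.~5.3.4--16]{knu}
removes this freedom without changing the size.

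(c)
Our result concerns size only.  Sweeps are sequential, so {\sc Median}
has large depth, whereas the networks of \cite{jima} have depth
$O(\lg n)$.  We don't know whether the size $(\frac12+o(1))n\lg n$ can
be attained in logarithmic depth.

(d)
The wirings of Lems.~\ref{l:sample}, \ref{l:order} and \ref{l:part}
are obtained by random choice, and we give no explicit ones.  The $o(1)$
terms decrease very slowly, so the construction is not meant for
practical input sizes.
\end{remarks}

\end{document}
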